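\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fn}{\mathfrak n}
\newcommand{\g}{\gamma}
\newcommand{\G}{\Gamma}
\newcommand{\gd}{\delta}
\newcommand{\gt}{\theta}
\newcommand{\gb}{\beta}
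\newcommand{\gw}{\omega}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[Zaremba's conjecture for almost all integers]{An elementary proof of Zaremba's conjecture for almost all integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bourgain and Kontorovich proved that almost every admissible integer is the denominator of a continued fraction with partial quotients in a given alphabet of large dimension. We give a short, self-contained proof, valid for dimension above $5/6$ and with a power saving in the exceptional set.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Main Theorems}

Let $\cA\subset\N$ be a finite set, the {\bf alphabet}, and consider continued fractions
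$$
[a_1,a_2,\dots]=\cfrac1{a_1+\cfrac1{a_2+\ddots}},\qquad a_j\in\cA .
$$
The infinite ones form a set $\fC_\cA$, whose Hausdorff dimension we denote by $\gd_\cA$. The {\bf multiplicity} of $d\in\N$ counts the reduced fractions $b/d\in(0,1)$ with a finite expansion of this form, and $\fD_\cA$ is the set of $d$ of positive multiplicity. An integer is {\bf admissible} if it is congruent to an element of $\fD_\cA$ to every modulus. We write $\fA_\cA$ for the set of such integers.

Zaremba \cite{Zar} conjectured that $\fD_{\{1,\dots,A\}}=\N$ for some $A$. Bourgain and Kontorovich \cite[Theorem 1.2]{BK} proved that this set has density one for $A=50$, and Huang \cite{Hua} reduced $A$ to $5$. Our purpose is to give a simple proof.

\begin{thm}\label{thm:main}
For some $c>0$, the set $\fD_{\{1,2,3,4,5\}}$ omits only $O(N^{1-c})$ of the integers in $[1,N]$.
\end{thm}

This is a special case of a statement about general alphabets.

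\begin{thm}\label{thm:mainN}
Let $\gd_\cA>5/6$ and $\vep>0$. There is an effectively computable $c=c(\cA,\vep)>0$ such that all but $O(N^{1-c})$ integers in $[N/2,N]$ have multiplicity
$$
\gg N^{2\gd_\cA-1-\vep}.
$$
The implied constants depend only on $\cA$ and $\vep$. The same conclusion holds for $\gd_\cA>4/5$, provided that
\begin{equation}\label{eq:gcd}
\gcd\{a-a':a,a'\in\cA\}=1 .
\end{equation}
\end{thm}

\begin{rmk}
Since $\fD_\cA\subset\fA_\cA\subset\Z$, Theorem \ref{thm:mainN} gives
$$
\frac{\#(\fD_\cA\cap[N/2,N])}{\#(\fA_\cA\cap[N/2,N])}=1+O(N^{-c}).
$$
With $\vep=1/1000$ it therefore contains all of \cite[Theorem 1.8]{BK}, where the dimension must exceed $307/312$ and the error term is $O(N^{-c/\log\log N})$.
\end{rmk}

\begin{rmk}
What is new here is the proof. The threshold $5/6$ was reached by Frolenkov and Kan \cite{FK} for a positive proportion of integers, and by Huang for density one. Kan lowered it to $4/5$ in \cite{Kan3}. He later went further \cite{Kan4,Kan5} and covered the alphabet $\{1,2,3,4\}$, which we do not. Power savings were obtained by Bourgain \cite{Bou} and by Magee, Oh and Winter \cite{MOW}, in both cases by modifying the argument of \cite{BK}.
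\end{rmk}

\begin{rmk}
Recent preprints of Shkredov \cite{Shk} and Zhang \cite{Zha} treat every denominator, for a very large $A$. Their method is different, and rests on product theorems and the Bourgain--Gamburd machine in $\SL_2(\Z/q)$.
\end{rmk}

\begin{rmk}
None of the results just mentioned is used below. Theorem \ref{thm:mainN} needs only textbook Fourier analysis, on $\R^n$ and on finite groups, and elementary number theory. For Theorem \ref{thm:main} we also quote the numerical value $\gd_{\{1,\dots,5\}}=0.8368\ldots$ from \cite{Jen}.
\end{rmk}

\subsection{Matrices and Local Obstructions}

Put $g_a=\sm011a$. A {\bf word} of length $k\ge0$ is a product
$$
\g=g_{a_1}\cdots g_{a_k}=\begin{pmatrix}*&b\\c&d\end{pmatrix},\qquad a_j\in\cA .
$$
For $k\ge1$ we have $b/d=[a_1,\dots,a_k]$ in lowest terms. We write
$$
d(\g)=d,\qquad y_\g=(b,d),\qquad z_\g=(c,d).
$$
The problem is thus to find the values taken by $d(\g)$.

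Condition \eqref{eq:gcd} ensures that quotients of words of equal length generate $\SL_2(\Z)$, and it holds automatically when $\gd_\cA>5/6$. For this reason admissibility never enters the argument. In particular there are no local obstructions above dimension $5/6$, as Huang \cite{Hua} expected.

\subsection{Overview of the Method}

As in \cite{BK}, we apply the circle method and exploit the bilinear identity $d(uv)=\langle z_u,y_v\rangle$. The argument is shortened in three places.

First, we build no ensemble of matrices. Each word is weighted by the probability that a fixed random walk visits it. Stopping the walk factors these weights exactly, at any scale and from either end. One system of weights then serves both the major and the minor arcs.

Second, the minor arcs are handled by one application of Cauchy--Schwarz and Parseval, in the manner of Kaufman's proof of the projection theorem \cite{Kau}. What remains is to bound the weight of the words $v$ for which $y_v$ has a given direction, both in $\R^2$ and modulo $q$. The first condition nearly determines the beginning of $v$, and the second then nearly determines its end. This way of cutting a word, and the resulting exponent $4/5$, are due to Kan \cite{Kan3}.

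Third, on the major arcs we dispense with the counting theorems of \cite{Lal,BGS} and the expansion theorem of \cite{BV}. It suffices to show that an average of $d(\g)^{it}$, twisted by a representation of $\SL_2(\Z/q)$, decays exponentially along the walk. In large dimension this can be done by hand. Integration by parts treats large $t$, and the multiplicity argument of Sarnak--Xue \cite{SX} and Gamburd \cite{Gam} treats large $q$. We iterate these gains using Dolgopyat's weighted norm \cite{Dol}. Much more general estimates for such twisted operators are proved in \cite{MOW}. The idea of deriving them from an oscillatory integral appears in \cite{Li,MN}.

\subsection{Plan of the Paper}

Basic facts on words are collected in \S\ref{sec:prod}. The weights are constructed in \S\ref{sec:weights}, where we also state the decay estimate, Proposition \ref{prop:mix}. The major and minor arcs occupy \S\ref{sec:maj} and \S\ref{sec:min}, and the theorems are deduced in \S\ref{sec:pf}. Proposition \ref{prop:mix} is proved in \S\ref{sec:mix}.

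\subsection*{Notation}

We write $\gd=\gd_\cA$ and $e(x)=e^{2\pi ix}$, and take $N$ large. Constants may depend on $\cA$, on the exponent $s$ fixed in \S\ref{sec:weights}, and on $\vep$ where it occurs. For a real vector or matrix, $|\cdot|$ is the largest absolute value of an entry. In \S\ref{sec:min}, $\|\cdot\|$ is the corresponding distance to $\Z$ or $\Z^2$. We put $y\wedge y'=y_1y_2'-y_2y_1'$. The matrices $U=\sm1101$ and $V=\sm1011$ generate $\SL_2(\Z)$, which maps onto $\SL_2(\Z/q)$ for every $q$.

\section{Matrix Products}\label{sec:prod}

We recall some standard facts. A word has non-negative entries, of which $d$ is the largest, and its rows and columns are primitive vectors. Its transpose is the reversed word. Since $d(uv)=\langle z_u,y_v\rangle$, we have
\begin{equation}\label{eq:mult}
d(u)d(v)\le d(uv)\le2d(u)d(v).
\end{equation}
Words map $[0,1]$ into itself by M\"obius transformations, with $\g0=b/d$. Setting $j(\g,x)=cx+d$, we have for $x,x'\in[0,1]$ that
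\begin{equation}\label{eq:cocycle}
j(uv,x)=j(u,vx)\,j(v,x),\qquad|\g x-\g x'|\le d(\g)^{-2}|x-x'| .
\end{equation}
A rational in $(0,1)$ has just one expansion of even length. So a word of even length is determined by $\g0$, hence by $y_\g$, and (on transposing) also by $z_\g$.

As $\g$ runs over the words of length $k$, the intervals $\g[0,1]$ cover $\fC_\cA$. By \eqref{eq:cocycle} and the definition of Hausdorff dimension,
\begin{equation}\label{eq:dim}
\sum_{\g\text{ of length }k}d(\g)^{-2s}\to\infty\quad\text{as }k\to\infty,\qquad\text{whenever }0<s<\gd .
\end{equation}

\begin{lem}\label{lem:gcd}
If $\gd>5/6$, then \eqref{eq:gcd} holds.
\end{lem}

\begin{proof}
Suppose that \eqref{eq:gcd} fails. Then the $i$th smallest letter is at least $2i-1$. Put $\ell(\g)=d+\frac25c$, so that $\ell(\g g_a)=c+(a+\frac25)d$. We claim that
$$
\sum_{a\ge1\text{ odd}}\big(c+(a+\tfrac25)d\big)^{-5/3}\le\big(d+\tfrac25c\big)^{-5/3}\qquad(0\le c\le d,\ d>0).
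$$
By homogeneity we may assume $d+\frac25c=1$. The left side is convex on this segment, so only the endpoints $(c,d)=(0,1)$ and $(\frac57,\frac57)$ need checking. Convexity also gives
$$
\sum_{i\ge0}(x+2i)^{-5/3}\le f(x):=x^{-5/3}+(x+2)^{-5/3}+\tfrac34(x+3)^{-2/3}.
$$
The endpoint values are thus at most $f(\frac75)=0.980\ldots$ and $(\frac75)^{5/3}f(\frac{12}5)=0.982\ldots$, which proves the claim. By induction, $\sum\ell(\g)^{-5/3}\le1$ over the words of any given length. As $\ell\asymp d$, \eqref{eq:dim} gives $\gd\le5/6$.
\end{proof}

\begin{lem}\label{lem:gen}
Assume \eqref{eq:gcd}, and let $L\ge2$. The quotients $w'w^{-1}$ of words of length $L$ generate $\SL_2(\Z)$.
\end{lem}

\begin{proof}
Words differing only in the first letter give $g_ag_{a'}^{-1}=V^{a-a'}$, so the group contains $V$. Words beginning with $b$ and differing only in the second letter give $g_bV^{a-a'}g_b^{-1}=V^bU^{a-a'}V^{-b}$, so it contains $U$.
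\end{proof}

\section{Construction of the Weights}\label{sec:weights}

\subsection{The random walk}

From now on we assume \eqref{eq:gcd} and fix $s$ with $4/5<s<\gd$. In particular $s<1$. By \eqref{eq:dim} there is an even $L\ge2$ for which the set $W$ of words of length $L$ satisfies $\sum_{w\in W}d(w)^{-2s}\ge4$. Let $\gw$ be the probability measure on $W$ proportional to $d(w)^{-2s}$. Then $\gw(w)\le(2d(w))^{-2s}$.

Let $\G\subset\SL_2(\Z)$ be the free monoid generated by $W$, and extend $\gw$ to $\G$ multiplicatively. Both $\G$ and $\gw$ are invariant under transposition. Put $D=2\max_{w\in W}d(w)$. By \eqref{eq:mult}, for $\g\in\G$ and $w\in W$,
\begin{equation}\label{eq:wt}
\gw(\g)\le d(\g)^{-2s},\qquad2d(\g)\le d(\g w)\le Dd(\g).
\end{equation}

Let $\g_k=w_1\cdots w_k$, where the $w_i\in W$ are independent with law $\gw$. The total weight of a subset of $\G$ is the expected number of visits to it by this walk. Since $d$ at least doubles at each step,
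\begin{equation}\label{eq:mass}
\gw\{\g\in\G:T\le d(\g)\le CT\}\le1+\log_2C\qquad(T>0,\ C\ge1).
\end{equation}

For $T\ge1$, let $\cP_T$ be the set of possible positions of the walk at the first time that $d(\g_k)\ge T$. Then $\gw(\cP_T)=1$, and $T\le d<DT$ on $\cP_T$. Every $\g\in\G$ with $d(\g)\ge T$ factors uniquely as $uv$ with $u\in\cP_T$ and $v\in\G$. We also put
$$
\G_T=\{v\in\G:T/(8D)\le d(v)\le2T\}.
$$

\subsection{Non-concentration}

\begin{lem}\label{lem:frost}
Let $K\ge1$, and let $I$ be an interval of length $O(1/K)$. Only $O(1)$ elements $u\in\cP_{\sqrt K}$ have $u[0,1]\cap I\ne\emptyset$. Consequently, for $x\in[0,1]$,
$$
\bP(\g x\in I)\ll K^{-s}
$$
if $\g=\g_n$ with $4^n\ge K$, or if $\g$ has law $\gw$ on $\cP_T$ with $T^2\ge K$.
\end{lem}

\begin{proof}
The points $u0$ are distinct fractions with denominators below $D\sqrt K$, so they are at least $1/(D^2K)$ apart. Each $u[0,1]$ lies within $1/K$ of $u0$. This gives the first claim. For the second, $\g$ must begin with one of these $u$, and each occurs with probability $\gw(u)\le K^{-s}$.
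\end{proof}

\begin{lem}\label{lem:both}
Let $q\in\N$, $K\ge1$ and $T\ge16D^2\sqrt{qK}$. If $y\in\Z^2$ is primitive and $I$ is an interval of length $O(1/K)$, then
$$
\gw\{v\in\G_T:\ v0\in I,\ \ q\mid y\wedge y_v\}\ll(qK)^{-s}.
$$
\end{lem}

\begin{proof}
By \eqref{eq:mult} and the hypothesis on $T$, each $v\in\G_T$ factors in $\G$ as
$$
v=v_1v_2v_3,\qquad v_1\in\cP_{\sqrt K},\quad{}^tv_3\in\cP_{\sqrt q},\quad d(v_2)\asymp T/\sqrt{qK}.
$$
By Lemma \ref{lem:frost} there are $O(1)$ choices of $v_1$, each of weight at most $K^{-s}$. By \eqref{eq:mass} the choices of $v_2$ have total weight $O(1)$.

Fix $v_1$ and $v_2$, and suppose that $v_3\ne v_3'$ give elements $v,v'$ of our set. Both $y_v$ and $y_{v'}$ are multiples of $y$ modulo $q$. So $q$ divides the non-zero integer $y_v\wedge y_{v'}=y_{v_3}\wedge y_{v_3'}$, and
$$
|v_30-v_3'0|\ge\frac q{d(v_3)d(v_3')}\ge D^{-2}.
$$
This leaves $O(1)$ choices of $v_3$, each of weight at most $q^{-s}$.
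\end{proof}

\subsection{The decay estimate and the exponential sum}

Let $\cV_q$ be the set of primitive vectors in $(\Z/q)^2$, so that $\#\cV_q=q^2\prod_{p\mid q}(1-p^{-2})$. For $(a,q)=1$, M\"obius inversion gives $\sum_{y\in\cV_q}e(ay_2/q)=\mu(q)$. The mean value of $e(ay_2/q)$ on $\cV_q$ is therefore
$$
\nu(q):=\mu(q)/\#\cV_q .
$$

\begin{prop}\label{prop:mix}
Let $0<\tau\le1$. There is $c=c(\tau)>0$ such that, for all $k\ge0$ and $(a,q)=1$,
\begin{align}
\E\Big[d(\g_k)^{it}\Big(e\big(ad(\g_k)/q\big)-\nu(q)\Big)\Big]&\ll_\tau q^2(1+|t|)e^{-ck}&&(t\in\R),\label{eq:mix1}\\
\E\big[d(\g_k)^{it}\big]&\ll_\tau(1+|t|)e^{-ck}&&(|t|\ge\tau).\label{eq:mix2}
\end{align}
\end{prop}

The proof is in \S\ref{sec:mix}. Now fix a smooth function $\psi$ supported in $(1/4,2)$ and equal to $1$ on $[1/2,1]$. Define
$$
S_N(\gt)=\sum_{\g\in\G}\gw(\g)\,\psi\Big(\frac{d(\g)}N\Big)\,e(\gt d(\g)).
$$
For $n\in[N/2,N]$, the $n$th Fourier coefficient of $S_N$ is
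$$
R(n):=\gw\{\g\in\G:d(\g)=n\}.
$$

\section{Major Arcs Analysis}\label{sec:maj}

\subsection{Separating the modular and real variables}

\begin{prop}\label{prop:split}
There is a constant $0<\eta\le1$ such that, for $(a,q)=1$ and $\gb\in\R$,
\begin{equation}\label{eq:split}
S_N\Big(\frac aq+\gb\Big)=\nu(q)\int_\R\varpi_N(y)e(\gb y)\,dy+O\big(q^2(1+N|\gb|)^3N^{-\eta}\big).
\end{equation}
Here $\varpi_N$ is a smooth real function supported in $[N/4,2N]$. It satisfies $\varpi_N^{(i)}\ll N^{-1-i}$ for $0\le i\le3$, and it is positive and $\gg1/N$ on $[N/2,N]$.
\end{prop}

\begin{proof}
Let $k_0=\lfloor\log N/(2\log D)\rfloor$, so that $d(\g_k)\le\sqrt N$ for $k\le k_0$. Let $m$ be the sum over $k\ge k_0$ of the laws of $\log d(\g_k)$. By \eqref{eq:wt}, $m$ gives mass at most $2$ to any unit interval, and mass at least $1$ to $[\log N,\log DN]$.

Write $\hat f(t)=\int f(x)e^{-itx}dx$. Fix an even real Schwartz function $\Upsilon$ with $\hat\Upsilon=1$ on $[-1,1]$. For $\tau\in(0,1]$ to be chosen, put
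$$
\sigma(x)=\int\tau\Upsilon(\tau(x-x'))\,dm(x').
$$
Then $\sigma^{(i)}\ll\tau^i$ for $0\le i\le3$, uniformly in $\tau$ and $N$. For $f\in C_c^\infty(\R)$, let $[f]=\int|\hat f(t)|(1+|t|)\,dt$. Fourier inversion and \eqref{eq:mix2} give
\begin{equation}\label{eq:smooth}
\int f\,dm-\int f\sigma\,dx=\frac1{2\pi}\sum_{k\ge k_0}\int\hat f(t)\big(1-\hat\Upsilon(t/\tau)\big)\E[d(\g_k)^{it}]\,dt\ll_\tau[f]N^{-\eta},
\end{equation}
where $\eta=\min(1,c(\tau)/(2\log D))$.

Apply this first to $f(x)=f_0(x-\log N)$, where $f_0\ge0$ is a fixed bump function which is at least $1$ on $[0,\log D]$. Since $\sigma'\ll\tau$, we find for $|x-\log N|\le1$ that
$$
1\le\int f\,dm=\sigma(x)\int f_0+O(\tau)+O_\tau(N^{-\eta}).
$$
We fix $\tau$ so small that the term $O(\tau)$ is at most $1/2$. Then $\sigma(x)\gg1$ in this range.

Next take $f(x)=\psi(e^x/N)e(\gb e^x)$, for which $[f]\ll(1+N|\gb|)^3$. By Fourier inversion and \eqref{eq:mix1},
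$$
S_N\Big(\frac aq+\gb\Big)=\sum_{k\ge k_0}\E\big[e(ad(\g_k)/q)f(\log d(\g_k))\big]=\nu(q)\int f\,dm+O(q^2[f]N^{-\eta}).
$$
By \eqref{eq:smooth}, the proposition holds with $\varpi_N(y)=\psi(y/N)\sigma(\log y)/y$.
\end{proof}

\subsection{The main term}

Put $Q=N^{\eta/9}$. Let $\fM\subset\R/\Z$ be the union of the disjoint arcs $|\gt-a/q|\le Q/N$ with $q\le Q$ and $(a,q)=1$. Set
$$
\cM_N(n)=\int_\fM S_N(\gt)e(-n\gt)\,d\gt .
$$

\begin{thm}\label{thm:maj}
For $n\in[N/2,N]$, we have $\cM_N(n)\gg1/(N\log\log N)$.
\end{thm}

\begin{proof}
Insert \eqref{eq:split}. As $\fM$ has measure $O(Q^3/N)$, the error term contributes $O(Q^8N^{-1-\eta})=O(1/(QN))$. The integral in \eqref{eq:split} is $O((1+N|\gb|)^{-3})$, so we may extend the $\gb$ integration to $\R$ with an error of the same size. Hence
$$
\cM_N(n)=\varpi_N(n)\sum_{q\le Q}\nu(q)c_q(n)+O\Big(\frac1{QN}\Big),
$$
where $c_q$ is the Ramanujan sum. Since $|c_q(n)|\le(q,n)$, completing the series changes it by
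$$
\ll\sum_{\ell\mid n}\ell\sum_{q>Q,\ \ell\mid q}q^{-2}\ll\sum_{\ell\mid n}\frac1Q\ll Q^{-1/2}.
$$
The complete series equals
\[
\prod_{p\nmid n}\Big(1+\frac1{p^2-1}\Big)\prod_{p\mid n}\Big(1-\frac1{p+1}\Big)=\zeta(2)\frac{\varphi(n)}n\gg\frac1{\log\log N}.\qedhere
\]
\end{proof}

\section{Minor Arcs Analysis}\label{sec:min}

Define the {\bf height} of $\gt\in\R/\Z$ by
$$
h(\gt)=\min_{q\ge1}\max(q,N\|q\gt\|).
$$
Take a minimizing $q$, and let $a$ be an integer nearest to $q\gt$. Then
\begin{equation}\label{eq:height}
\gt=\frac aq+\gb,\qquad h(\gt)=qK,\qquad K=\max(1,N|\gb|),
\end{equation}
and $(a,q)=1$ by minimality. In particular $h>Q$ outside $\fM$.

\subsection{A bilinear estimate}

Let $ZT=N$ with $1\le Z\le N/4$, and let $\fn\subset\R/\Z$ be measurable. Give $\fn\times\G_T$ the product of Lebesgue measure and $\gw$. Call two of its points $(\gt,v)$ and $(\gt',v')$ {\bf close} if
\begin{equation}\label{eq:close}
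\|\gt y_v-\gt'y_{v'}\|\le1/Z .
\end{equation}

\begin{lem}\label{lem:bil}
Suppose that the points close to any given point have measure at most $\Lambda$. Then
$$
\int_\fn|S_N(\gt)|^2d\gt\ll Z^{2-2s}\Lambda .
$$
\end{lem}

\begin{proof}
For $\zeta\in\R^2/\Z^2$, put $G(\zeta)=\sum_{u\in\cP_Z}\gw(u)e(\langle z_u,\zeta\rangle)$. The $z_u$ are distinct, so $\int|G|^2=\sum\gw(u)^2\le Z^{-2s}$.

Each $\g$ contributing to $S_N$ factors uniquely as $uv$ with $u\in\cP_Z$, and then $v\in\G_T$ by \eqref{eq:mult}. Fix $\Phi\in C_c^\infty(\R^2)$ equal to $1$ on $[0,D]^2$. For $v\in\G_T$, write
$$
\Phi(z)\,\psi(\langle z,y_v\rangle/T)=\int_{\R^2}\phi_v(\xi)e(\langle z,\xi\rangle)\,d\xi .
$$
The derivatives of the left side are bounded uniformly in $v$, so $\phi_v(\xi)\ll(1+|\xi|)^{-3}$. Taking $z=z_u/Z$, we obtain
$$
S_N(\gt)=\sum_{v\in\G_T}\gw(v)\int_{\R^2}\phi_v(\xi)\,G(\gt y_v+\xi/Z)\,d\xi .
$$
By \eqref{eq:mass} and Cauchy--Schwarz,
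$$
|S_N(\gt)|^2\ll\sum_{v\in\G_T}\gw(v)\int_{\R^2}|G(\gt y_v+\xi/Z)|^2\frac{d\xi}{(1+|\xi|)^3}.
$$
Let $B\subset\R^2$ be a unit square. For any $\zeta$, the points $(\gt,v)$ with $\gt y_v\in\zeta-B/Z$ modulo $\Z^2$ are close to one another. The substitution $\zeta=\gt y_v+\xi/Z$ therefore gives
$$
\int_\fn\sum_{v\in\G_T}\gw(v)\int_B|G(\gt y_v+\xi/Z)|^2\,d\xi\,d\gt\le Z^2\Lambda\int|G|^2\le Z^{2-2s}\Lambda .
$$
It remains to sum over a tiling of $\R^2$ by unit squares, against the weight $(1+|\xi|)^{-3}$.
\end{proof}

In the next two proofs, $(\gt,v)$ is fixed and $(\gt',v')$ is close to it. We write $y=y_v$ and $y'=y_{v'}$, so that $|y|,|y'|\le2T$.

\subsection{The bound for moderate heights}

\begin{prop}\label{prop:mod}
There is $c_1>0$ such that, for $1\le H\le c_1N^{2/5}$,
$$
\int_{H<h(\gt)\le2H}|S_N(\gt)|^2d\gt\ll H^{4-5s}/N .
$$
\end{prop}

\begin{proof}
Take $\fn=\{H<h\le2H\}$ and $Z=25H^2$. If $c_1$ is small, then $T\ge16D^2\sqrt{2H}$. Write $\gt=a/q+\gb$ and $\gt'=a'/q'+\gb'$ as in \eqref{eq:height}. Then $q\le2H$ and $|\gb y|\le4H/(qZ)$, and likewise for the primed variables. So \eqref{eq:close} gives
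$$
\Big\|\frac{ay}q-\frac{a'y'}{q'}\Big\|\le\frac1Z\Big(1+\frac{4H}q+\frac{4H}{q'}\Big)\le\frac{20H^2}{qq'Z}<\frac1{qq'} ,
$$
and the left side must vanish. The points $ay/q$ and $a'y'/q'$ have exact orders $q$ and $q'$ in $\R^2/\Z^2$. Also $|\gb y-\gb'y'|\le8H/Z<1/2$. We conclude that
\begin{equation}\label{eq:rigid}
q'=q,\qquad a'y'\equiv ay\pmod q,\qquad|\gb y-\gb'y'|\le1/Z .
\end{equation}
Taking wedge products with $y'$ gives $q\mid y\wedge y'$ and $|\gb|\,|y\wedge y'|\le4T/Z$. Hence
$$
|v0-v'0|=\frac{|y\wedge y'|}{d(v)d(v')}\ll\min\Big(1,\frac1{N|\gb|}\Big)=\frac1K .
$$
By Lemma \ref{lem:both}, the possible $v'$ have total weight $\ll(qK)^{-s}\le H^{-s}$. Given $v'$, \eqref{eq:rigid} determines $a'$ modulo $q$, and confines $\gb'$ to an interval of length $O(1/N)$. So Lemma \ref{lem:bil} applies with $\Lambda\ll H^{-s}/N$.
\end{proof}

\subsection{The bound for large heights}

\begin{prop}\label{prop:large}
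If $H\asymp N^{2/5}$, then
$$
\int_{h(\gt)>H}|S_N(\gt)|^2d\gt\ll H^{4-5s}/N .
$$
\end{prop}

\begin{proof}
Take $\fn=\{h>H\}$ and $T=\frac12\sqrt H$, so that again $Z\asymp H^2$. The integer $\ell=y\wedge y'$ satisfies $|\ell|\le4T^2=H$. Taking the wedge product with $y'$ in \eqref{eq:close} gives $\|\ell\gt\|\le4T/Z=H/N$. As $h(\gt)>H$, this forces $\ell=0$, and so $v'=v$.

Now $(\gt-\gt')y$ is within $1/Z$ of some $z\in\Z^2$. Then $|z\wedge y|\le4T/Z<1$, so $z$ is an integer multiple of $y$. Thus $\|\gt-\gt'\|\le1/(Zd(v))\ll1/N$. Since $\gw(v)\ll H^{-s}$, Lemma \ref{lem:bil} applies with $\Lambda\ll H^{-s}/N$.
\end{proof}

\section{Proofs of Theorems \ref{thm:mainN} and \ref{thm:main}}\label{sec:pf}

\begin{proof}[Proof of Theorem \ref{thm:mainN}, given Proposition \ref{prop:mix}]
By Lemma \ref{lem:gcd}, it is enough to treat the case in which $\gd>4/5$ and \eqref{eq:gcd} holds. Choose $s$ with $\max(4/5,\gd-\vep/2)<s<\gd$. Let $\cE_N(n)$ be the $n$th Fourier coefficient of the restriction of $S_N$ to the complement of $\fM$. Thus $R(n)=\cM_N(n)+\cE_N(n)$ for $n\in[N/2,N]$.

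Apply Proposition \ref{prop:mod} to $H=Q,2Q,4Q,\dots$, and Proposition \ref{prop:large} to the first of these values exceeding $c_1N^{2/5}$. Since $5s>4$, Parseval's identity gives
$$
\sum_n|\cE_N(n)|^2\le\int_{h(\gt)>Q}|S_N(\gt)|^2d\gt\ll Q^{4-5s}/N .
$$
By Theorem \ref{thm:maj}, the number of $n\in[N/2,N]$ with $|\cE_N(n)|>\frac12\cM_N(n)$ is
$$
\ll NQ^{4-5s}(\log\log N)^2\ll N^{1-c},\qquad c=(5s-4)\eta/10 .
$$
Every other $n\in[N/2,N]$ has $R(n)\gg1/(N\log\log N)$. Distinct elements of $\G$ give distinct fractions. So by \eqref{eq:wt}, the multiplicity of such an $n$ is at least
\[
n^{2s}R(n)\gg N^{2s-1}/\log\log N\gg N^{2\gd-1-\vep}.\qedhere
\]
\end{proof}

Theorem \ref{thm:main} follows by summing over dyadic ranges, since $\gd_{\{1,\dots,5\}}>5/6$.

\begin{rmk}
All constants are effective. The dimension can be computed to any precision \cite{Hen}, so a rational $s$ can be found, and then $L$ by a finite search. The only appeal to compactness is in Lemma \ref{lem:modular}(ii). It concerns the maxima of finitely many explicit continuous functions on explicit compact sets, and these maxima can be computed.
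\end{rmk}

\section{Proof of the Decay Estimate}\label{sec:mix}

Let $t\in\R$. Let $\rho$ be an irreducible unitary representation of $\SL_2(\Z)$ which factors through some $\SL_2(\Z/r)$. We take $r$ minimal and call it the {\bf level} of $\rho$. In this section $\|\cdot\|$ is the norm on the space of $\rho$.

Let $u$ and $v$ be independent copies of $\g_n$, and define
$$
\lambda_n=\sup\big\|\E\big[j(uv,x)^{it}\rho(v)^*\xi_u\big]\big\| .
$$
The supremum is over $x\in[0,1]$ and over all families of vectors $(\xi_u)_{u\in W^n}$ with $\|\xi_u\|\le1$. We improve on the trivial bound $\lambda_n\le1$ in two ways, and then iterate.

\subsection{Cancellation from $t$}

\begin{lem}\label{lem:arch}
The following hold uniformly in $\rho$.
\begin{enumerate}
\item[(i)] If $1\le|t|\le4^n$, then $\lambda_n\ll|t|^{-1/8}$.
\item[(ii)] If $\tau\le|t|\le4^n$ and $n$ exceeds a constant, then $\lambda_n\le1-\kappa$ with $\kappa=\kappa(\tau)>0$.
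\end{enumerate}
\end{lem}

\begin{proof}
Fix $x$, and put $X={}^tu\,0$ and $Y=vx$. These are independent, and Lemma \ref{lem:frost} applies to both. By \eqref{eq:cocycle},
$$
j(uv,x)=d(u)\,(1+XY)\,j(v,x).
$$
Pair the vector in the definition of $\lambda_n$ with a unit vector. The result has the form $\Sigma=\E[(1+XY)^{it}\langle\alpha_u,\alpha'_v\rangle]$, with $\|\alpha_u\|,\|\alpha_v'\|\le1$. Let $X',Y'$ be independent copies of $X,Y$. Applying Cauchy--Schwarz in $v$, and then in the resulting pair $u,u'$, gives
$$
|\Sigma|^4\le B(t):=\E_{X,X'}\big|\E_Y(1+XY)^{it}(1+X'Y)^{-it}\big|^2=\E\cos(t\Delta),
$$
where
$$
\Delta=\log\frac{(1+XY)(1+X'Y')}{(1+X'Y)(1+XY')}.
$$

(i) Fix $X'$, and let $f(z)=\E_Y(1+zY)^{it}(1+X'Y)^{-it}$. Expanding $|f|^2$ or $|f'|^2$ produces the phase $t\log\frac{1+zY}{1+zY'}$, whose derivative in $z$ is $\frac{t(Y-Y')}{(1+zY)(1+zY')}$. One integration by parts and Lemma \ref{lem:frost} give
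$$
\int_0^1\big(|f|^2+t^{-2}|f'|^2\big)dz\ll\E\min\Big(1,\frac1{|t||Y-Y'|}\Big)\ll\sum_{i\ge0}2^{-i}\Big(\frac{2^i}{|t|}\Big)^s\ll|t|^{-s}.
$$
Cut $[0,1]$ into $\lceil|t|\rceil$ equal intervals $J$. For each of them,
$$
\sup_J|f|^2\ll|t|\int_J\big(|f|^2+t^{-2}|f'|^2\big)dz,\qquad\bP(X\in J)\ll|t|^{-s}.
$$
Hence $\E|f(X)|^2\ll|t|^{1-2s}$. So $B(t)\ll|t|^{-1/2}$, which proves (i).

(ii) By the above, there is a constant $t_1\ge1$ with $B(t)\le1/2$ for $t_1\le|t|\le4^n$. Suppose that $\tau\le|t|<t_1$ and $4^n\ge2t_1$. Choose $\ell\in\N$ with $t_1\le\ell|t|\le2t_1$. The inequality $1-\cos\ell z\le\ell^2(1-\cos z)$ gives
\[
1-B(t)\ge\frac{1-B(\ell t)}{\ell^2}\ge\frac{\tau^2}{8t_1^2}.\qedhere
\]
\end{proof}

\subsection{Cancellation from $\rho$}

We need two preliminary bounds. The first goes back to Frobenius for prime $r$; see \cite[Lemma 7.1]{BG} for prime powers.

\begin{lem}\label{lem:dimrho}
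We have $\dim\rho\gg_\vep r^{1-\vep}$.
\end{lem}

\begin{proof}
The representation $\rho$ is a tensor product of irreducible representations whose levels are the prime powers exactly dividing $r$. By the divisor bound, it suffices to show that $\dim\rho\ge r/8$ when $r=p^k$.

In $\SL_2(\Z/p^k)$, the conjugates of $U^{p^{k-1}}$ generate the kernel of reduction modulo $p^{k-1}$. For $k=1$ this holds because $U$ is conjugate to $V^{-1}$. For $k\ge2$ the kernel consists of the matrices $I+p^{k-1}A$ with $A$ traceless modulo $p$. These $A$ are spanned by the three conjugate matrices $\sm0100$, $\sm00{-1}0$ and $\sm{-1}1{-1}1$.

It follows that $\rho(U)$ has an eigenvalue $\zeta$ of exact order $p^k$. For each unit $x$, a diagonal matrix conjugates $U$ to $U^{x^2}$, so $\zeta^{x^2}$ is also an eigenvalue. This gives at least $\varphi(p^k)/4\ge p^k/8$ distinct eigenvalues.
\end{proof}

\begin{lem}\label{lem:coll}
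Let $r\ge2$ and $2^n\ge r^{5/4}$. The law $\pi_n$ of $\g_n$ modulo $r$ satisfies
$$
\sum_{g\in\SL_2(\Z/r)}\pi_n(g)^2\ll r^{-5s/2}\log^2r .
$$
\end{lem}

\begin{proof}
Put $T=r^{5/4}$. The walk reaches $\cP_T$ by time $\lceil\log_2T\rceil\le n$. Split $\pi_n$ into $O(\log r)$ parts according to this time. The later steps convolve each part with a probability measure, which does not increase its $\ell^2$ norm. So it suffices to prove that
\begin{equation}\label{eq:coll}
\bP(\g\equiv\g'\bmod r)\ll T^{-2s},
\end{equation}
where $\g,\g'$ are independent with law $\gw$ on $\cP_T$.

If $\g\equiv\g'$, then $\g'=g\g$ with $g\in\SL_2(\Z)$, $g\equiv I\pmod r$ and $|g|\ll T^2$. Fix such a $g$, and let $(\alpha,\alpha')$ be a row containing an entry of size $|g|$. If $g\g\in\cP_T$, then $|\alpha\cdot\g0+\alpha'|\le D$. When $|g|\ge2D$, this forces $|\alpha|\ge|g|/2$. In all cases, then, $\g0$ lies in an interval of length $O(1/|g|)$ depending only on $g$. By Lemma \ref{lem:frost} and \eqref{eq:wt},
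$$
\bP(\g'=g\g)\ll T^{-2s}|g|^{-s}.
$$

We now count the $g\ne I$ with $g\equiv I\pmod r$ and $|g|\le X$. There are none unless $X\ge r/2$. There are $O(X/r)$ choices of $g_{11}$. Since $g_{11}g_{22}\equiv1\pmod{r^2}$, there are then $O(1+X/r^2)$ choices of $g_{22}$. The equation $g_{12}g_{21}=g_{11}g_{22}-1$ leaves $O(X^\vep)$ choices for the other entries, unless $g_{11}g_{22}=1$. That case contributes $O(X/r)$ matrices in all. The count is thus $\ll X^\vep(X/r+X^2/r^3)$. Summing dyadically over $X\ll r^{5/2}$, we get
$$
\sum_g|g|^{-s}\ll1+r^{3\vep}\big(r^{3/2-5s/2}+r^{2-5s/2}\big).
$$
As $s>4/5$, this is bounded for small $\vep$, and \eqref{eq:coll} follows.
\end{proof}

\begin{lem}\label{lem:modular}
Put $c_0=(5s-4)/8$. The following hold uniformly in $t$.
\begin{enumerate}
\item[(i)] If $2^n\ge r^{5/4}$, then $\lambda_n\ll r^{-c_0}$.
\item[(ii)] If $\dim\rho\ge2$ and $n\ge1$, then $\lambda_n\le1-\kappa$ with $\kappa=\kappa(r)>0$.
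\end{enumerate}
\end{lem}

\begin{proof}
(i) We may assume $r\ge2$. Fix $u$ and $x$. The operator $\E_v[j(uv,x)^{it}\rho(v)^*]$ has the form $\sum_gf(g)\rho(g)^*$, where $f$ is a function on $\SL_2(\Z/r)$ with $|f|\le\pi_n$. By Plancherel's formula and the last two lemmas, the square of its norm is at most
$$
\frac{\#\SL_2(\Z/r)}{\dim\rho}\sum_g|f(g)|^2\ll_\vep r^{2-5s/2+\vep}=r^{-4c_0+\vep}.
$$

(ii) Write $v=wv'$ with $w\in W$, and condition on $u$ and $v'$. This gives
$$
\lambda_n\le\max\Big\|\sum_{w\in W}\gw(w)\,\zeta_w\,\rho(w)^*\xi\Big\| ,
$$
the maximum being over unit vectors $\xi$ and complex numbers $\zeta_w$ of modulus one. If it were equal to $1$, then at a maximizing point all the vectors $\zeta_w\rho(w)^*\xi$ would coincide. So $\xi$ would be an eigenvector of every $\rho(w'w^{-1})$. By Lemma \ref{lem:gen} it would span an invariant line, which is impossible. Finally, there are only finitely many $\rho$ of level $r$, up to equivalence.
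\end{proof}

\subsection{Proof of Proposition \ref{prop:mix}}

Suppose that $\dim\rho\ge2$ or $|t|\ge\tau$, and put $M=r+|t|$. Constants may now depend on $\tau$. We claim that there are a constant $c>0$ and an integer $n=n(\rho,t)\ge1$ with
\begin{equation}\label{eq:gain}
\lambda_n+2^{1-n}M\le e^{-2cn},\qquad e^{2cn}\ll M .
\end{equation}
If $M$ exceeds a large constant $M_0$, take $n=\lceil2\log_2M\rceil$. One of $r$ and $|t|$ is at least $M/2$, and $c_0<1/8$. So part (i) of Lemma \ref{lem:arch} or \ref{lem:modular} gives $\lambda_n+2^{1-n}M\le M^{-c_0/2}$. If $M\le M_0$, part (ii) of one of these lemmas gives $\lambda_n\le1-\kappa$ for all $n$ beyond a constant, with a constant $\kappa>0$. We then fix such an $n$ with $2^{1-n}M_0\le\kappa/2$. In both cases \eqref{eq:gain} holds once $c$ is small enough.

For a Lipschitz function $F$ from $[0,1]$ to the space of $\rho$, define
$$
\cL F(x)=\sum_{w\in W}\gw(w)\,j(w,x)^{it}\rho(w)^*F(wx).
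$$
By \eqref{eq:cocycle}, $\cL^kF(x)=\E[j(\g_k,x)^{it}\rho(\g_k)^*F(\g_kx)]$. Clearly $\|\cL F\|_\infty\le\|F\|_\infty$. We also have
\begin{align*}
\Lip(\cL^{2n}F)&\le|t|\,\|F\|_\infty+16^{-n}\Lip F,\\
\|\cL^{2n}F\|_\infty&\le\lambda_n\|F\|_\infty+4^{-n}\Lip F .
\end{align*}
The first inequality holds because $\log j(\g,\cdot)$ is $1$-Lipschitz and $\g_k$ is $4^{-k}$-Lipschitz on $[0,1]$. For the second, write $\g_{2n}=uv$, replace $F(uvx)$ by $F(u0)$, and apply the definition of $\lambda_n$ to the vectors $\rho(u)^*F(u0)$.

By \eqref{eq:gain}, $\cL^{2n}$ therefore contracts the norm $\|F\|_\infty+2^{-n}\Lip F$ by the factor $e^{-2cn}$. Apply this $\lfloor k/(2n)\rfloor$ times to a constant function $F=\xi$, bound the remaining steps in the supremum norm, and evaluate at $x=0$. We obtain
\begin{equation}\label{eq:decay}
\big\|\E[d(\g_k)^{it}\rho(\g_k)^*\xi]\big\|\le e^{2cn-ck}\|\xi\|\ll(r+|t|)e^{-ck}\|\xi\| .
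\end{equation}
For the trivial representation this is \eqref{eq:mix2}.

For \eqref{eq:mix1}, give $\cV_q$ the uniform probability measure, and let $\SL_2(\Z)$ act on the functions of mean zero in $L^2(\cV_q)$. This representation has no invariant line. Indeed, the action on $\cV_q$ is transitive, so a common eigenfunction vanishes nowhere. Each of $U$ and $V$ fixes a point of $\cV_q$, so both have eigenvalue $1$. The function is then a non-zero constant, which does not have mean zero.

Thus \eqref{eq:decay} applies to every irreducible constituent, with $r\le q$. By orthogonality it applies to the function $\xi(y)=e(ay_2/q)-\nu(q)$, with $q$ in place of $r$. That is, the function
$$
y\mapsto\E[d(\g_k)^{it}\,\xi(\g_ky)]
$$
has $L^2$ norm $\ll(q+|t|)e^{-ck}$. Its value at $y=(0,1)$ is the left side of \eqref{eq:mix1}, and is at most $(\#\cV_q)^{1/2}\le q$ times this norm. This proves Proposition \ref{prop:mix}, and with it Theorems \ref{thm:mainN} and \ref{thm:main}.\qed

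\end{document}
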